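\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\pB}{\mathcal{B}}
\newcommand{\pE}{\mathcal{E}}
\newcommand{\pH}{\mathcal{H}}
\newcommand{\pK}{\mathcal{K}}
\newcommand{\pL}{\mathcal{L}}
\newcommand{\pM}{\mathcal{M}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\tnk}{\mathrm{TN}_k}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}
\title{Instantons and Parabolic Bundles for All Compact Groups}
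\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Donaldson identified the framed instantons on Euclidean four-space with framed holomorphic bundles on the projective plane. Cherkis and Hurtubise conjectured an analogue on the multi-Taub-NUT manifolds, for the classical groups and generic asymptotic holonomy. We prove this Kobayashi--Hitchin correspondence for every compact connected group and every holonomy, assuming nothing of the instanton beyond finite energy. Calorons are included. We also show that every instanton is asymptotically Abelian with the optimal error $O(r^{-2})$, which answers a question of Cherkis and Stern, and that every moduli space with degenerate holonomy can be identified with one of generic holonomy.
\end{abstract}

\section{Introduction}

Our subject is the classification of instantons, that is, anti-self-dual connections with square integrable curvature, on the multi-Taub-NUT manifolds $\tnk$. We allow $k=0$, when the manifold is $\bR^3\times S^1$ and the instantons are called calorons. On $\bR^4$ and on the ALE spaces there are two classifications, one by matrices \cite{ADHM,KN} and one by holomorphic bundles on a compactification \cite{Do84,Ba}. On $\tnk$ the matrices give way to the bows of Cherkis \cite{Ch}, and one has to keep track of the limit $z$ of the holonomy around the circles at infinity.

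Cherkis and Hurtubise \cite{CH} treat the classical groups when $z$ has distinct eigenvalues. They extend an instanton to a holomorphic bundle on a ruled surface $X$, with flags along two curves $C_0$ and $C_\infty$. They then match such bundles with bow complexes, which yield bow solutions by the work of Nakajima and Takayama \cite{NT}. The return from bundles to instantons is left there as a conjecture. For $U(n)$, under the same hypothesis on $z$, Cherkis, Larra\'in-Hubach and Stern \cite{CLS} have since proved that the Nahm transform identifies instantons with bow solutions. For unitary calorons see \cite{ChaH,Ta}; for other groups, families of calorons were constructed by Norbury \cite{No} and by Foscolo and Ross \cite{FR}.

Much less is known when $z$ is not generic, although examples go back to Etesi and Hausel \cite{EH}. Cherkis and Stern \cite{CS} recently showed that the curvature always decays quadratically, and that the connection is asymptotically Abelian with an error $o(1/r)$. They ask whether this weak error, as against $O(r^{-2})$ in the generic case, reflects a new phenomenon \cite[Remark 1.8]{CS}. We know of no earlier classification on $\tnk$ for arbitrary holonomy, or for the exceptional groups.

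The correspondences that we establish fit into a diagram:
\[
\begin{matrix}
\begin{pmatrix}\text{Instantons on }\tnk,\\ \text{any holonomy }z\end{pmatrix}
&\longleftrightarrow&
\begin{pmatrix}\text{Parabolic bundles}\\ \text{on $X$ of type }z\end{pmatrix}\\[3mm]
\Big\updownarrow&&\Big\updownarrow\\[3mm]
\begin{pmatrix}\text{Instantons on }\tnk,\\ \text{generic holonomy }z'\end{pmatrix}
&\longleftrightarrow&
\begin{pmatrix}\text{Bundles on }X\\ \text{with two full flags}\end{pmatrix}
\end{matrix}
\]
For the classical groups, the bottom row is the conjecture of \cite{CH}, and its right-hand entry is the one tied there to bows. Both rows are instances of our main result, whose terms are defined in Sections \ref{sec:inst} and \ref{sec:par}.

\begin{theorem}\label{main}
Let $G$ be a compact connected Lie group, let $z\in G$ have centraliser $L$, and let $k\geq0$. Fix any complex structure in the hyperk\"ahler family of $\tnk$. Extending the underlying holomorphic bundle to $X$ gives an $L$-equivariant bijection between
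\begin{itemize}
\item the set $\pM_z$ of framed $G$-instantons on $\tnk$ with asymptotic holonomy $z$;
\item the set $\pB_z$ of framed parabolic $G^c$-bundles on $X$ of type $z$.
\end{itemize}
The magnetic charge of the instanton is the splitting type of the Levi bundle along $C_0$.
\end{theorem}

No stability condition is needed. Dividing by $L$ classifies the unframed instantons. For a fixed charge the bijection is continuous in both directions (Proposition \ref{cont}), and the vertical arrows of the diagram are Proposition \ref{generic}. The proof also answers the question of \cite{CS}.

\begin{theorem}\label{sharp}
Every $G$-instanton on $\tnk$ has, outside a compact set, a gauge in which it is $A_0+a$, where $A_0$ is one of the Abelian instantons of Section \ref{sec:ab} and $|\nabla^ja|\leq C_jr^{-2-j}$ for all $j\geq0$.
\end{theorem}

Several of the techniques have a history. The model for Theorem \ref{main} is Jarvis's classification of Euclidean monopoles by rational maps \cite{Ja}, and the reading of charges as splitting types goes back to Murray \cite{Mu}. The extension over $C_0$ and $C_\infty$ by growth rates follows \cite{Bi,CH}. Correcting an approximate metric by Dirichlet problems and a Green potential is the method of \cite{Ba,Ja,Ni}; Mochizuki \cite{Mo} remarked that it should apply to ALF spaces. The work here lies in three places: a polynomial rate of convergence at infinity, an extension over the fibre at infinity that is canonical even when $L$ is not Abelian, and an accurate approximate metric. From \cite{CS} we use only the quadratic decay of the curvature. We do not study the hyperk\"ahler metrics of the moduli spaces, nor the ALF spaces of type $D$.

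\section{The Taub-NUT manifolds}

\subsection{The manifolds}

Write $\bR^3=\bC\times\bR$, with coordinates $(\eta,t)$. Fix $\ell>0$ and distinct points $p_i=(\eta_i,t_i)$, $i=1,\dots,k$, and let $r$ and $r_i$ be the distances to $0$ and to $p_i$. The manifold $M=\tnk$ has a circle action with quotient $\bR^3$, generator $\partial_\theta$ and connection form $\varpi$. Its metric is
\[
V(|d\eta|^2+dt^2)+V^{-1}\varpi^2,\qquad V=\ell+\sum_i\frac1{2r_i}.
\]
On invariant functions the Laplacian is $V^{-1}\Delta_{\bR^3}$. The direction of the $t$-axis selects a complex structure. In it $\eta$ is holomorphic, and there are holomorphic functions $\xi,\psi$ of weights $1,-1$ with $\xi\psi=\prod_i(\eta-\eta_i)$ and
\[
|\xi|=e^{\ell t}\prod_i(r_i+t-t_i)^{1/2},\qquad |\psi|=e^{-\ell t}\prod_i(r_i-t+t_i)^{1/2}.
\]
The $\eta_i$ need not be distinct.

Fix a large $R_0$, and put $\Omega_R=\{|\eta|>R\}$ and $\Omega_\pm=\Omega_{R_0}\cup\{\pm t>R_0\}$. The sets $\Omega_\pm$ cover the end of $M$. Define
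\[
q=\prod_i(\eta-\eta_i)^{1/k}=\eta+O(1)\ \text{ on }\Omega_{R_0},\qquad
w_\pm=\frac1{2k}\sum_i\log\big(r_i\pm(t-t_i)\big)\ \text{ on }\Omega_\pm;
\]
for $k=0$ take $q=\eta$ and $w_\pm=\frac12\log(r\pm t)$. The $w_\pm$ are harmonic, and on the overlap $w_++w_-=\log|q|$ and $\xi\psi=q^k$.

On $\Omega_+$ we use the holomorphic coordinates $\eta$ and $\zeta=\log\xi=x+\ii\theta$. Since $\partial_tx=V$, along each cylinder $\eta=\text{constant}$ we have
\begin{equation}\label{w}
0<\partial_xw_+\leq C/r,\qquad w_+=\pm\tfrac12\log|x|+O(1)\quad\text{as }x\to\pm\infty.
\end{equation}
The metric is $V|d\eta|^2+V^{-1}|d\zeta-2(\partial_\eta x)\,d\eta|^2$, with $\partial_\eta x$ taken at fixed $t$. Thus the coordinate vector fields, their covariant derivatives and $dw_+$ are bounded on $\Omega_+$. The same holds on $\Omega_-$, with $\psi,-t,w_-$ in place of $\xi,t,w_+$.

We write $T=O_*(r^{-a})$ if $|\nabla^jT|\leq C_jr^{-a-j}$ for all $j\ge0$, and $T=O_*(r^{-\infty})$ if this holds for all $a$. Near a point with $r=\rho$ large, take the part of $M$ over a ball of radius $\rho/2$ in $\bR^3$, pass to its universal cover, and divide lengths by $\rho$. As $\rho\to\infty$ these \emph{rescaled charts} converge smoothly to a flat one, so interior elliptic estimates hold in them with uniform constants.

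\subsection{The compactification}

We use the surface $X$ of \cite{CH}. One first adds a point to each end of each fibre of $\eta$. This produces a curve $C_\infty$ at $t=+\infty$, with equation $1/\xi=0$, and a curve $C_0$ at $t=-\infty$, with equation $1/\psi=0$. One then adds a fibre $F_\infty$ over $\eta=\infty$, with coordinate $\xi\in\bP^1$. The result is $\bP^1\times\bP^1$ blown up $k$ times, and $M=X\setminus(C_0\cup F_\infty\cup C_\infty)$.

\section{Instantons on $\tnk$}\label{sec:inst}

We fix an embedding $G\subset U(n)$ and use the operator norm on matrices. Let $L$ and $L^c$ be the centralisers of $z$ in $G$ and in its complexification $G^c$; they need not be connected. Let $\fl$ be the Lie algebra of $L$.

\subsection{Abelian instantons}\label{sec:ab}

A \emph{twisted frame} of a principal bundle is a multivalued frame $e$ which becomes $ez$ after one turn of the circle action. It is regarded as a function of $\log\xi$ on $\Omega_+$ and near $F_\infty$, and of $\log\psi$ on $\Omega_-$. If $e$ and $eg$ are twisted frames, then $g$ becomes $z^{-1}gz$ after one turn; we call such a function twisted.

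A \emph{charge} is an element $\nu\in\ii\fl$ with $e^{2\pi\ii\nu}=z^k$. The eigenvalues of $\ad\nu$ on $\fl^c$ are then integers. Given $\nu$, let $E_0$ be the holomorphic $G^c$-bundle on $\Omega_+\cup\Omega_-$ with holomorphic twisted frames $s_\pm$ over $\Omega_\pm$, glued by
\[
s_-=s_+q^{-\nu}.
\]
The condition on $\nu$ makes the monodromies of the two sides agree. Declaring the frames $s_\pm e^{\mp\nu w_\pm}$ unitary reduces $E_0$ to a $G$-bundle $P_0$. Its Chern connection $A_0$ has curvature $2\nu\,\db\partial w_+$ on $\Omega_+$, and is anti-self-dual because the $w_\pm$ are harmonic. It reduces to a maximal torus containing $z$ and $e^{\ii\bR\nu}$.

In the frame $s_+e^{-\nu w_+}$, the restriction of $A_0$ to a cylinder is $\ii\nu(\partial_xw_+)\,d\theta$. So this frame is parallel along the ray
\[
\gamma=\{\eta=0,\ \theta=0,\ t>R_0\},
\]
and the holonomy around the circles tends to $z$.

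\subsection{$G$-instantons}

Our starting point is the following result, applied to the associated vector bundle.

\begin{theorem}[{Cherkis and Stern \cite[Theorem 1.6]{CS}}]\label{decay}
An anti-self-dual unitary connection on $\tnk$, $k\geq0$, with curvature $F\in L^2$ satisfies $|F|\leq Cr^{-2}$.
\end{theorem}

In particular, in a parallel frame along $\gamma$ the holonomy around the circles has a limit.

\begin{definition}
A \emph{framing} of an instanton $(P,A)$, with asymptotic holonomy $z$, is a parallel frame along $\gamma$ in which this limit is $z$. We let $\pM_z$ be the set of isomorphism classes of framed instantons; $L$ acts on it by changing the framing. An \emph{asymptotic gauge} of charge $\nu$ is an isomorphism $\sigma:P_0\to P$ outside a compact set such that $\sigma^*A-A_0=O_*(r^{-1-\epsilon})$ for some $\epsilon>0$, and $\sigma s_+e^{-\nu w_+}$ approaches the framing along $\gamma$.
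\end{definition}

\begin{proposition}\label{gauge}
Every framed instanton has an asymptotic gauge. Any two, $\sigma$ and $\sigma'$, have the same charge, and $\sigma^{-1}\sigma'\to1$ at infinity.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to a monopole.} Theorem \ref{decay} and Yang--Mills regularity in the rescaled charts give $F=O_*(r^{-2})$. Let $\Hol$ be the section of $\Ad P$ given by the holonomy around the circles. Its covariant derivative is an integral of $\iota_{\partial_\theta}F$ around the circle. Hence $\nabla\Hol=O_*(r^{-2})$, and $\Hol$ lies within $O(1/r)$ of the conjugacy class of $z$. Using a tubular neighbourhood of this class, write
\[
\Hol=Ze^{-2\pi\varphi},
\]
where $Z$ is conjugate to $z$ and $\varphi=O_*(r^{-1})$ commutes with $Z$. Both $Z$ and $\varphi$ are equivariant functions of $\Hol$, so they are parallel along the circles.

Lift $\partial_\theta$ to $P$ horizontally for the connection $A-\varphi\varpi$, and let $\pL$ be the Lie derivative along the lift. Its flow preserves $Z$ and $\varphi$, and at time $2\pi$ is the gauge transformation $Z$. We claim that $\pL A=\iota_{\partial_\theta}F+d_A\varphi$ is $O_*(r^{-\infty})$.

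On $\ad P$-valued one-forms along a single circle, $\pL$ is skew-adjoint and $e^{2\pi\pL}=\Ad Z^{-1}$, so its spectrum lies in a fixed discrete set. An element of its kernel is invariant under the flow, and so commutes with $Z$. The integral of $\pL A$ along the flow from $0$ to $2\pi$ is $Z^{-1}d_AZ$. This is orthogonal to the centraliser of $Z$, because $Z$ stays in one conjugacy class. Therefore $\pL A$ is orthogonal to the kernel, and $\|\pL A\|\leq C^m\|\pL^{m+1}A\|$ in $L^2$ of the circle, for every $m$. On the other hand $\pL=\nabla_{\partial_\theta}+O_*(r^{-1})$, so $\pL^{m+1}A=O_*(r^{-2-m})$. The claim follows by interpolation.

Consequently $d_AZ=O_*(r^{-\infty})$ as well. The frames in which $Z=z$ form an $L$-bundle. Project $A$ to a connection on this bundle, and average it over the flow; this makes sense since $z$ is central in $L$. We have changed $A$ by $O_*(r^{-\infty})$, and obtained an invariant connection $B+V^{-1}\Phi\varpi$, where $\Phi=V\varphi$ and the lifted vector field is horizontal for $B$. The adjoint bundle, with $B$, $F_B$ and $\Phi$, descends to the exterior of a ball in $\bR^3$. By Kronheimer's reduction \cite{Kr}, for a suitable orientation,
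\[
F_B=*d_B\Phi+O_*(r^{-\infty}).
\]

\emph{Step 2: the rate.} We use the standard argument for a gradient flow near a nondegenerate critical orbit. Put $\tau=\log r$ and $\chi=r\Phi$, pass to a radial gauge, and view $(B,\chi)$ as a path of fields on the unit sphere $S^2$. Let $\Psi=(\alpha_1,\alpha_0)=(\partial_\tau B,\partial_\tau\chi)$. Then $\chi$, $F_B$ and $\Psi$ are bounded with all their derivatives. Writing $\equiv$ for equality up to terms which, with their derivatives, decay faster than any exponential in $\tau$, we have
\begin{equation}\label{flow}
\alpha_1\equiv-*d_B\chi,\qquad \alpha_0\equiv *F_B+\chi.
\end{equation}
It follows that
\[
\partial_\tau\int_{S^2}\big(\langle *F_B,\chi\rangle+\tfrac12|\chi|^2\big)\equiv\|\Psi\|^2 .
\]
So $\|\Psi\|^2$ is integrable in $\tau$, and $\Psi\to0$ with all derivatives. Differentiating (\ref{flow}) gives $\partial_\tau\Psi\equiv\pH\Psi$ and $\mathcal D\Psi\equiv0$, where
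\[
\pH\Psi=\big(-*(d_B\alpha_0+[\alpha_1,\chi]),\ *d_B\alpha_1+\alpha_0\big),\qquad
\mathcal D\Psi=d_B^*\alpha_1+[\alpha_0,\chi].
\]
The operator $\pH$ is symmetric, and $\partial_\tau\pH$ is a multiplication operator tending to zero.

For large $\tau$, every pair $\Psi'=(\alpha_1',\alpha_0')$ satisfies
\begin{equation}\label{coercive}
\|\Psi'\|\leq C(\|\pH\Psi'\|+\|\mathcal D\Psi'\|).
\end{equation}
Suppose not. Along a sequence $\tau\to\infty$ the pairs $(B,\chi)$ converge smoothly, up to gauge, to a pair with $d_B\chi=0$ and $*F_B=-\chi$. Since $(\pH,\mathcal D)$ has injective symbol, we obtain for this limit a nonzero $\Psi'$ with $\pH\Psi'=0$ and $\mathcal D\Psi'=0$. Split the adjoint bundle into the kernel and the image of $\ad\chi$.
\begin{itemize}
\item The kernel is flat, hence trivial. There $\alpha_0'$ is constant and equal to $-*d\alpha_1'$, so it vanishes. Then $\alpha_1'$ is a harmonic one-form on $S^2$, and vanishes too.
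\item On the image, write $\alpha_0'=[\chi,v]$. The first component of $\pH\Psi'=0$ gives $\alpha_1'=d_Bv$. Then $\mathcal D\Psi'=0$ reads $d_B^*d_Bv-(\ad\chi)^2v=0$, and so $v=0$.
\end{itemize}
This contradiction proves (\ref{coercive}). Hence, for some $c>0$ and large $\tau$,
\[
\partial_\tau^2\|\Psi\|^2\equiv4\|\pH\Psi\|^2+2\langle(\partial_\tau\pH)\Psi,\Psi\rangle\geq c\|\Psi\|^2-e^{-\tau}.
\]
As $\|\Psi\|$ is bounded, the maximum principle shows that it decays exponentially. By interpolation, $\Psi$ and all its derivatives are $O(r^{-\epsilon})$ for some $\epsilon\in(0,1)$.

\emph{Step 3: the limit.} The horizontal lifts of the rays in $\bR^3$, one of which is $\gamma$, identify the end of $M$ with $\Sigma\times[\tau_0,\infty)$, where $\Sigma$ is a circle bundle of degree $\pm k$ over $S^2$. Parallel transport along them commutes with the lifted flow. By Step 2, $B$ and $\chi$ converge to $B_\infty$ and $\chi_\infty$ on $\Sigma$, and
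\begin{equation}\label{expansion}
A=B_\infty+\frac{\chi_\infty}{rV}\,\varpi+O_*(r^{-1-\epsilon}).
\end{equation}
Derivatives along the circles gain a factor $1/r$ here because the error is invariant up to $O_*(r^{-\infty})$.

The section $\chi_\infty$ is parallel, the curvature of $B_\infty$ is $-\chi_\infty$ times the area form, and its holonomy around the circles is $z$. The framing provides a frame at the end of $\gamma$; in it write $\chi_\infty=\ii\nu/2$. Every loop in $\Sigma$ is homotopic to a multiple of a circle, so Stokes' theorem expresses all holonomies of $B_\infty$ in terms of $z$ and $\nu$. In particular $k$ turns of a circle bound a surface covering $S^2$ once, which gives $z^k=e^{4\pi\chi_\infty}=e^{2\pi\ii\nu}$. Thus $\nu$ is a charge.

The model $A_0$ of this charge has $\Phi=\ii\nu\,\partial_tw_+$, and so has an expansion (\ref{expansion}) with the same $z$ and $\chi_\infty$. The two limiting connections have the same holonomies. Hence there is an isomorphism between them matching the frames, and its radial extension is the required $\sigma$.

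Finally, the leading term of $F$ along $\gamma$, read in the framing, determines $\nu$. For two asymptotic gauges, $\sigma^{-1}\sigma'$ tends to $1$ along $\gamma$ and has covariant derivative $O(r^{-1-\epsilon})$. The level sets of $r$ have diameter $O(r)$, so it tends to $1$ everywhere.
\end{proof}

We call $\nu$ the \emph{magnetic charge}, and write $\pM_z=\bigsqcup_\nu\pM(z,\nu)$.

\section{Parabolic bundles on $X$}\label{sec:par}

\subsection{Framed bundles}

\begin{definition}
A \emph{parabolic bundle of type $z$} is a holomorphic principal $G^c$-bundle on $X\setminus(C_0\cup C_\infty)$, together with a class of holomorphic twisted frames, called \emph{tame}, near each point of $C_0\cup C_\infty$. The classes obey the rule that if $e$ is tame, then $eg$ is tame exactly when $g$ and $g^{-1}$ are locally bounded along the curve.
\end{definition}

Expanding such a $g$ in a Fourier series along the circles shows that it converges, exponentially in $|t|$, to a holomorphic function of $\eta$ with values in $L^c$. We call this its \emph{residue}. The residues are the transition functions of two $L^c$-bundles $\Gr_+$ and $\Gr_-$ over the $\eta$-plane, the \emph{Levi bundles} along $C_\infty$ and $C_0$. Like all holomorphic principal bundles on $\bC$, they are trivial.

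Let $f$ be a holomorphic twisted frame on a neighbourhood of $F_\infty$, away from $C_0\cup C_\infty$, which is tame along both curves. By Liouville's theorem any other is $fa$, with $a(\eta)\in L^c$ holomorphic at $\eta=\infty$. Given trivialisations $\bar e_\pm$ of $\Gr_\pm$, we write, for large $|\eta|$,
\[
\bar e_\pm=f\lambda_\pm(\eta),\qquad\lambda_\pm(\eta)\in L^c,
\]
meaning equality of residues. The function $\lambda_+$ is single valued, while $\lambda_-$ is multiplied by $z^{-k}$ when $\eta$ circles infinity, since $\xi\psi=q^k$.

\begin{definition}
A \emph{framing} is such a frame $f$, taken up to $f\mapsto fa$ with $a(\infty)=1$, for which the Levi bundle along the complete curve $C_\infty$ is trivial. That is, $\lambda_+=1$ for a suitable representative $f$ and a suitable $\bar e_+$. We let $\pB_z$ be the set of isomorphism classes of framed parabolic bundles; $L$ acts on it by changing $f$.
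\end{definition}

To relate this to familiar objects, write $z=e^{2\pi\ii\mu}$ and untwist the frames by $\xi^{-\mu}$ or $\psi^{\mu}$. A parabolic bundle is then a parahoric torsor, as in \cite{BaS}. Suppose that $L$ is connected and that $|\alpha(\mu)|<1$ for all roots $\alpha$, as one can always arrange for $U(n)$. It is then an ordinary $G^c$-bundle on $X$, with reductions to opposite parabolic subgroups along $C_0$ and $C_\infty$. A framing is a trivialisation along $F_\infty\cup C_\infty$ in which the reductions are standard. For $U(n)$ and distinct eigenvalues, these are the bundles of \cite[Theorem 3.1]{CH}, with the two flags transverse on $F_\infty$.

\subsection{The charge, and a normal form}

For $\beta\in\ii\fl$, let $Q^\pm(\beta)$ be the group of those $g\in L^c$ for which $e^{s\beta}ge^{-s\beta}$ has a limit as $s\to\pm\infty$. The limit lies in the centraliser $H(\beta)$ of $\beta$ in $L^c$; we call it the Levi component of $g$. Those $g$ with limit $1$ form a unipotent group $N^\pm(\beta)$. Multiplication $N^+(\beta)\times Q^-(\beta)\to L^c$ is an open embedding, and $L^c=L\cdot Q^-(\beta)$. We omit $\beta$ from the notation when $\beta=\nu$.

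We say that a framed bundle has \emph{charge} $\nu$ if, for suitable $f$ and $\bar e_\pm$,
\begin{equation}\label{charge}
\lambda_+=1,\qquad\lambda_-=a\,q^{-\nu},\qquad a\text{ holomorphic at }\infty,\quad a(\infty)=1.
\end{equation}
Thus $\nu$ is the splitting type of the Levi bundle along $C_0$. One may replace $q$ by $\eta$ in this definition.

\begin{lemma}
Every framed bundle has exactly one charge. Thus $\pB_z=\bigsqcup_\nu\pB(z,\nu)$.
\end{lemma}

\begin{proof}
Take $\lambda_+=1$. Changing $\bar e_-$ by a constant, we may suppose that $\lambda_-$ lies in the identity component of $L^c$. Modulo the centre of this group, which contains $z$, it is single valued and defines a bundle on $\bP^1$. Grothendieck's theorem \cite{Gr} reduces this bundle to a maximal torus. The two changes of trivialisation lift to $L^c$, as their domains are contractible. So $\lambda_-=a\lambda b$, with $a$ holomorphic at infinity, $b$ entire, and $\lambda$ in the complexification of a maximal torus of $L$. Expanding $\log\lambda$ in a Laurent series and changing $\bar e_-$, we reach $\lambda_-=a\eta^{-\nu_0}$ for some charge $\nu_0$ and a new $a$.

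Write $a(\infty)=cm$, with $c\in L$ and $m\in Q^-(\nu_0)$. The function $\eta^{\nu_0}m^{-1}\eta^{-\nu_0}c^{-1}$ is polynomial in $\eta$. Multiplying $\bar e_-$ by it gives (\ref{charge}) with $\nu=c\nu_0c^{-1}$.

If $\nu$ and $\nu'$ are both charges, then $\eta^\nu a\eta^{-\nu'}$ and its inverse are entire, for some $a$ with $a(\infty)=1$. Let $\Pi_u$ and $\Pi'_{u'}$ be the spectral projections of the Hermitian matrices $\nu$ and $\nu'$. For $u<u'$ the entire function $\eta^{u-u'}\Pi_ua\Pi'_{u'}$ tends to zero, so it vanishes, and $\Pi_u\Pi'_{u'}=0$. Using the inverse, $\Pi'_{u'}\Pi_u=0$ for $u'<u$. Hence $\nu=\nu'$.
\end{proof}

Now let $\beta\in\ii\fl$ commute with $\nu$ and satisfy $Q^\pm(\beta)\subset Q^\pm(\nu)$. Until Section \ref{sec:bows} we only need $\beta=\nu$. A triple $(f,\bar e_+,\bar e_-)$ is \emph{adapted} if
\[
\lambda_+\in N^+(\beta),\qquad q^\nu\lambda_-\in Q^-(\beta),
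\]
and the Levi component of $q^\nu\lambda_-$ is holomorphic at $\infty$, with value $1$ there. It is \emph{normal} if $u_+=\lambda_+$ and $u_-=q^\nu\lambda_-$ are themselves holomorphic at $\infty$, with value $1$.

\begin{lemma}\label{normal}
A parabolic bundle with a class of frames $f$ is a framed bundle of charge $\nu$ if and only if it has an adapted triple. An adapted triple can be made normal by multiplying $\bar e_\pm$ by entire functions with values in $N^\pm(\beta)$. The normal triple is unique.
\end{lemma}

\begin{proof}
A holomorphic map from $\{|\eta|>R\}$ to a unipotent group is the product of a map equal to $1$ at infinity and an entire map. This follows from Laurent expansion and induction along the central series, and it proves the second statement.

Given (\ref{charge}), factor $a=u_+^{-1}m$ near infinity, with $u_+\in N^+(\beta)$ and $m\in Q^-(\beta)$. Replacing $f$ by $fu_+^{-1}$ gives $\lambda_+=u_+$ and $q^\nu\lambda_-=q^\nu mq^{-\nu}$. This triple is adapted, because $H(\beta)$ centralises $\nu$. Conversely, given a normal triple, replace $f$ by $fu_+$. We obtain (\ref{charge}) with $a=u_+^{-1}(q^{-\nu}u_-q^\nu)$, which tends to $1$ because $u_-\in Q^-(\nu)$.

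Suppose that $(f,\bar e_\pm)$ and $(fa,\bar e_\pm b_\pm)$ are both normal, with $a(\infty)=1$. Then
\[
b_+=u_+^{-1}au_+',\qquad b_-=u_-^{-1}(q^\nu aq^{-\nu})u_-'.
\]
The entire function $b_+$ tends to $1$, so $b_+=1$ and $a\in N^+(\beta)\subset Q^+(\nu)$. It follows that $q^\nu aq^{-\nu}\to1$, and so $b_-=1$. Now $q^\nu aq^{-\nu}$ lies in $N^+(\beta)\cap Q^-(\beta)=\{1\}$.
\end{proof}

\section{From instantons to bundles}

Fix a charge $\nu$. An \emph{admissible pair} is a holomorphic $G^c$-bundle $E$ on $M$ with a smooth isomorphism $\sigma:E_0\to E$ outside a compact set, such that
\[
\sigma^*\db_E=\db_{E_0}+b,\qquad b=O_*(r^{-1-\epsilon}),\quad\epsilon>0.
\]
An instanton with an asymptotic gauge gives such a pair. We will extend every admissible pair to $X$.

\subsection{Holomorphic frames at infinity}

We write $\|g\|$ for the pointwise norm of an endomorphism of $E_0$. If $g$ is its twisted matrix in the frame $s_\pm$, then $\|g\|=|e^{\pm\nu w_\pm}ge^{\mp\nu w_\pm}|$. Limits as $t\to\pm\infty$, and bounds along the cylinders, are understood locally uniformly in $\eta$.

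\begin{lemma}\label{fourier}
Let $g$ be a twisted matrix function, holomorphic along the cylinders.
\begin{enumerate}
\item Suppose that $g$ is $G^c$-valued, and that $\|g\|$ and $\|g^{-1}\|$ are bounded as $t\to\pm\infty$. Then $g$ and $g^{-1}$ are bounded, the residue of $g$ lies in $Q^\pm$, and $e^{\pm\nu w_\pm}ge^{\mp\nu w_\pm}$ tends to its Levi component. Conversely, if $g$ is bounded with residue in $N^\pm$, then $\|g-1\|\to0$.
\item If $\|g\|$ is bounded on a whole cylinder and tends to $0$ as $t\to+\infty$, then $g=0$ on it.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\Omega_+$, expand $g$ in modes $e^{\kappa\zeta}g_{\kappa,j}$, where $\kappa$ runs through a discrete set of reals and $[\nu,g_{\kappa,j}]=jg_{\kappa,j}$. A mode has norm $e^{\kappa x+jw_+}|g_{\kappa,j}|$. By (\ref{w}), it is bounded as $x\to+\infty$ exactly when $\kappa<0$, or $\kappa=0$ and $j\leq0$. It then tends to zero unless $\kappa=j=0$, which is also the only mode bounded at both ends. The argument on $\Omega_-$ is symmetric.
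\end{proof}

\begin{proposition}\label{frames}
For an admissible pair, the equation $\db_{E_0}g+bg=0$ has the following solutions among the $G^c$-automorphisms of $E_0$.
\begin{itemize}
\item For large $R$, a solution $g_F$ on $\Omega_R$, with $\|g_F-1\|\leq C|\eta|^{-\epsilon}$ and $\|g_F-1\|\to0$ as $t\to+\infty$.
\item For each disc $\Delta\subset\bC$ and large $T$, solutions $g_\pm$ on $\{\eta\in\Delta,\ \pm t>T\}$, with $\|g_\pm-1\|\to0$ as $t\to\pm\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
By symmetry it suffices to find $g_F$ and $g_+$. We work in the frame $s_+$, and write $w=w_+$ and $b=b_1\,d\bar\zeta+b_2\,d\bar\eta$.

Split $\mathfrak g^c$ into joint eigenspaces, on which $\Ad z^{-1}=e^{2\pi\ii\kappa}$ and $\ad\nu=j$. If $e^{2\pi\ii\kappa}\neq1$, take $\kappa\in(0,1)$. Otherwise take $\kappa=0$ when $j\geq0$, and $\kappa=1$ when $j<0$. On each eigenspace let $\pK$ be convolution over the cylinder with
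\[
K(\zeta)=\frac{e^{\kappa\zeta}}{\pi(e^\zeta-1)}.
\]
This is a right inverse of $\partial_{\bar\zeta}$ on twisted functions, and does not depend on $\eta$. Measured in $\|\cdot\|$, its kernel is
\[
|K(\zeta-\zeta')|\,e^{j(w(\zeta)-w(\zeta'))}.
\]
In a direction in which $K$ decays exponentially, so does this product, since $\partial_xw$ is small. The remaining cases are $\kappa=0$ with $x<x'$, and $\kappa=1$ with $x>x'$. In both, the second factor is at most $1$, by (\ref{w}); in the latter it tends to zero as $x\to+\infty$. So the kernel is at most $C(1+\mathrm{dist}(\zeta,\zeta')^{-1})$, and tends to zero as $x\to+\infty$ for fixed $\zeta'$.

Consequently, if $\|h\|\leq r^{-1-\epsilon}$, then $\|\pK h\|\leq C|\eta|^{-\epsilon}$ on a whole cylinder in $\Omega_R$. On a half-cylinder $t\geq T$, with $h$ extended by zero, $\|\pK h\|\leq CT^{-\epsilon}$. In both cases $\|\pK h\|\to0$ as $x\to+\infty$.

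Put $J(s)=s/(e^s-1)$. Then $g=e^v$ solves $\partial_{\bar\zeta}g+b_1g=0$ provided that
\[
v=-\pK\big(J(\ad v)\,b_1\big).
\]
Consider the Banach space of continuous twisted $\mathfrak g^c$-valued functions $v$ on the cylinder, or on a half-cylinder $x\geq x_0$, for which $\|v\|$ is bounded and tends to zero as $x\to+\infty$. For large $R$ or $x_0$, the right-hand side is a contraction of its unit ball. This gives $v$, with $\|v\|\leq C|\eta|^{-\epsilon}$ in the first case.

The norms for nearby values of $\eta$ are equivalent, since $\partial_\eta w$ is bounded. The bound on $\nabla b$ makes $b_1$ a $C^1$ function of $\eta$ with values in the space of functions of norm $O(r^{-1-\epsilon/2})$. By the implicit function theorem, $v$ is a $C^1$ function of $\eta$ with values in our Banach space. Hence
\[
\Gamma=g^{-1}(\partial_{\bar\eta}g+b_2g)
\]
is a continuous function of $\eta$ with values in that space. Integrability of $\db_{E_0}+b$ shows that $\Gamma$ is holomorphic in $\zeta$. On whole cylinders, Lemma \ref{fourier}(2) gives $\Gamma=0$, and we take $g_F=g$.

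On half-cylinders, increase $x_0$ so that $\|\Gamma\|$ is small over $\overline\Delta$. Let $\mathcal C$ be the Cauchy transform on $\Delta$ at fixed $\zeta$, and solve $v'=-\mathcal C(J(\ad v')\Gamma)$. This is again a contraction, now among continuous twisted functions on $\overline\Delta\times\{x\geq x_0\}$ which are holomorphic in $\zeta$ and tend to zero in norm. Take $g_+=ge^{v'}$. Both $g_F$ and $g_+$ are continuous weak solutions, and so are smooth.
\end{proof}

\subsection{The extension to $X$}

Given an admissible pair, extend $E$ across $F_\infty$ by the holomorphic twisted frame $f=\sigma g_Fs_+$. Declare $f$, and the frames $\sigma g_\pm s_\pm$, to be tame. By Lemma \ref{fourier}(1) these declarations are consistent, and independent of the choice of $g_\pm$. By Lemma \ref{fourier}(2), $f$ is the only holomorphic twisted frame which, measured through $\sigma$ against $s_+$, is bounded with bounded inverse and tends to $1$ as $t\to+\infty$. Call the result $\pE(E,\sigma)$.

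\begin{proposition}\label{extension}
The bundle $\pE(E,\sigma)$ lies in $\pB(z,\nu)$. For two admissible pairs of charge $\nu$, a holomorphic isomorphism $\phi:E\to E'$ extends to an isomorphism of framed bundles if and only if $\sigma'^{-1}\phi\sigma\to1$ at infinity.
\end{proposition}

\begin{proof}
By Lemma \ref{fourier}(1), any two of the frames $\sigma g_\pm s_\pm$ differ by a function with residue in $N^\pm$. They therefore reduce $\Gr_\pm$ to $N^\pm$, and we choose $\bar e_\pm$ to be sections of these reductions. As $g_F^{-1}g_+\to1$, we have $\lambda_+\in N^+$. At the other end,
\[
\sigma g_-s_-=fq^{-\nu}\,(g_F^{-1}g_-),
\]
the last factor being written in the frame $s_-$. Its residue lies in $Q^-$, with Levi component $1+O(|\eta|^{-\epsilon})$. This component is holomorphic in $\eta$, and so extends over infinity with value $1$. The triple is thus adapted, and Lemma \ref{normal} gives the first statement.

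If $\sigma'^{-1}\phi\sigma\to1$, then $\phi$ takes the solutions of Proposition \ref{frames} for $E$ to solutions with the same limits for $E'$. So it preserves tame frames, and $\phi f=f'$.

Conversely, an isomorphism of framed bundles takes adapted triples to adapted triples. By Lemma \ref{normal}, $\phi f=f'$, and $\phi\bar e_\pm$ differs from $\bar e_\pm'$ by a function with values in $N^\pm$. The first fact gives $\sigma'^{-1}\phi\sigma=g_F'g_F^{-1}=1+O(|\eta|^{-\epsilon})$ in norm, uniformly in $t$. The second, with Lemma \ref{fourier}(1), gives $\sigma'^{-1}\phi\sigma\to1$ as $t\to\pm\infty$, uniformly for bounded $\eta$. Together they give convergence at infinity.
\end{proof}

Propositions \ref{gauge} and \ref{extension} provide well defined maps
\begin{equation}\label{map}
\pM(z,\nu)\longrightarrow\pB(z,\nu).
\end{equation}
Changing the framing by $c\in L$ replaces $\nu$, $s_\pm$, $f$ by $c^{-1}\nu c$, $s_\pm c$, $fc$. So the union of these maps is $L$-equivariant.

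\section{Rebuilding the instanton}

\subsection{An approximate solution}

We regard a reduction of $E$ to $G$ as a Hermitian metric $h$ on the associated vector bundle. Its Chern connection is anti-self-dual exactly when $\Lambda F_h=0$, where $\Lambda$ is contraction with the K\"ahler form.

\begin{lemma}\label{approx}
Every element of $\pB(z,\nu)$ is $\pE(E,\sigma)$ for an admissible pair such that $b=O_*(r^{-2})$, and such that the reduction $h_0=\sigma(P_0)$ satisfies $\Lambda F_{h_0}=O_*(r^{-7/2})$.
\end{lemma}

\begin{proof}
Let $E$ be the restriction to $M$, and take the normal triple, with $u_\pm$ defined and close to $1$ on $|\eta|>R$.

Cover $|\eta|\leq2R$ by finitely many discs carrying tame frames with residue $\bar e_+$. On $|\eta|>R$ the frame $fu_+$ has this residue. On overlaps, the ratios of these frames tend to $1$ exponentially in $t$, with all derivatives. Interpolating successively, by cutting off the logarithms of the ratios in $\eta$, we get a smooth twisted frame $e_+$ for large $t$. It equals $fu_+$ for $|\eta|>2R$, and elsewhere is exponentially close to a tame frame with residue $\bar e_+$. In the same way we get $e_-$ for large $-t$, equal to $fq^{-\nu}u_-$ for $|\eta|>2R$.

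Write $u_-=e^{c/\eta}u$, choosing $c$ in the Lie algebra of $H(\nu)$ so that the Levi component of $u$ is $1+O(\eta^{-2})$. In the cone $|\eta|\leq\pm t\leq2|\eta|$ we have $w_\pm=\frac12\log r+O(1)$. The eigenvalues of $\ad\nu$ on the Lie algebras of $N^+$ and $N^-$ are respectively $\leq-1$ and $\geq1$. So in the respective cones, and in the norm of $E_0$,
\begin{equation}\label{small}
\log u_+=O_*(r^{-3/2}),\qquad\log u=O_*(r^{-3/2}).
\end{equation}
These two factors can be cut off cheaply. The factor $e^{c/\eta}$ is too large for that, and we remove it with the harmonic functions
\[
Y_\pm=\pm\partial_\eta\log(r\pm t)=\frac{\pm\bar\eta}{2r(r\pm t)},\qquad Y_+-Y_-=\frac1\eta.
\]
Let $\varrho$ be a smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For large $r$ define
\begin{align*}
\sigma s_+&=f\exp\big(\varrho(t/|\eta|)\log u_+\big)\,e^{cY_+}&&\text{for }t\geq-|\eta|,\\
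\sigma s_-&=fq^{-\nu}e^{c/\eta}\exp\big(\varrho(-t/|\eta|)\log u\big)\,e^{cY_-}&&\text{for }t\leq|\eta|,
\end{align*}
where the right-hand sides are read as $e_\pm e^{cY_\pm}$ when $\pm t\geq2|\eta|$. As $c$ commutes with $\nu$, the two formulae agree for $|t|\leq|\eta|$.

The element $c$ is a parallel endomorphism of $E_0$, and $\db Y_+=\db Y_-$ is a globally defined form which is $O_*(r^{-2})$. By (\ref{small}),
\[
b=c\,\db Y_\pm+O_*(r^{-5/2}).
\]
The Chern connection of $h_0$ is $A_0+b-b^*$. Since $\Lambda F_{A_0}=0$ and $\Lambda\partial\db Y_\pm=0$, we get $\Lambda F_{h_0}=O_*(r^{-7/2})$.

Finally, measured through $\sigma$, the frame $f$ and its inverse are bounded along the cylinders, and $f$ tends to $s_+$ as $t\to+\infty$. The tame frames with residue $\bar e_\pm$ tend to $s_\pm$. Hence $\pE(E,\sigma)$ is the bundle we started from.
\end{proof}

\subsection{The Kobayashi--Hitchin correspondence}

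We use three known facts about a holomorphic vector bundle with metrics $h_0$ and $h=h_0e^S$.
\begin{itemize}
\item On a compact connected K\"ahler manifold with nonempty boundary there is a unique $h$ with $\Lambda F_h=0$ and $h=h_0$ on the boundary. It is the limit of the Hermitian Yang--Mills heat flow starting at $h_0$ (Donaldson \cite{Do92}).
\item If $\Lambda F_h=0$, then $\Delta\log\tr e^S\geq-C|\Lambda F_{h_0}|$, with $C$ a universal constant and $|\cdot|$ the operator norm. If also $\Lambda F_{h_0}=0$, then $\tr e^S$ is subharmonic \cite[Lemma 3.1]{Si}.
\item If $\Lambda F_h=0$ on a ball of bounded geometry, then bounds on $S$, and on $F_{h_0}$ and its derivatives, give bounds on all derivatives of $S$ on a smaller ball (Bando and Siu \cite[Proposition 1]{BS}; see \cite[Theorem C.1]{JW}).
\end{itemize}

\begin{proposition}\label{solve}
In the situation of Lemma \ref{approx}, $E$ has a reduction $h=h_0e^S$ to $G$ with $\Lambda F_h=0$ and $S=O_*(r^{-1})$.
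\end{proposition}

\begin{proof}
Extend $h_0$ to a reduction over all of $M$, as one can since $G^c/G$ is contractible. Solve the Dirichlet problem on $\{r\leq\rho\}$, obtaining $h_0e^{S_\rho}$. The curvature of a reduction takes values in the adjoint bundle, so the heat flow is tangent to the space of reductions. Hence $h_0e^{S_\rho}$ is a reduction to $G$.

Let $v$ be the Newtonian potential on $\bR^3$ of $V(1+r)^{-7/2}$. It is positive, bounded and $O(1/r)$, and on $M$ it satisfies $\Delta v=-(1+r)^{-7/2}$ weakly. Apply the second fact and the maximum principle to the $m$-th symmetric power of the vector bundle. If $s$ is the largest eigenvalue of $S_\rho$, this gives
\[
ms\leq Cmv+\log\dim\mathrm{Sym}^m\bC^n,
\]
with $C$ independent of $m$ and $\rho$. Letting $m\to\infty$, and treating the dual bundle likewise, we find $|S_\rho|\leq Cv$. By the third fact, a subsequence converges smoothly on compact sets to a solution $S$ with $|S|\leq Cv$.

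The third fact also applies uniformly in the rescaled charts, because $F_{h_0}=O_*(r^{-2})$, and it bounds all derivatives of $S$ there. Put $\Upsilon=(1-e^{-\ad S})/\ad S$. The equation $\Lambda F_h=0$ reads
\[
\Lambda\db\big(\Upsilon\,\partial_{h_0}S\big)=-\Lambda F_{h_0}.
\]
After multiplying by $\Upsilon^{-1}$, we view it as a linear elliptic equation for $S$ with scalar symbol, whose coefficients are bounded with all their derivatives. In the rescaled chart at distance $\rho$, $S$ is $O(\rho^{-1})$ and the right-hand side is $O(\rho^{-3/2})$ with all derivatives. The Schauder estimates give $S=O_*(r^{-1})$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{sharp}]
We must show that (\ref{map}) is bijective.

Suppose that two framed instantons give isomorphic framed bundles. By Proposition \ref{extension} there is a holomorphic isomorphism $\phi$ between them which tends to $1$ in asymptotic gauges. The function $\tr(\phi^*\phi)+\tr(\phi^*\phi)^{-1}$ is subharmonic, is at least $2n$, and tends to $2n$ at infinity. It is therefore constant, and $\phi$ is unitary. So $\phi$ is an isomorphism of $G$-bundles preserving the Chern connections. It takes one framing to a parallel frame asymptotic to the other, and hence preserves framings. This proves injectivity.

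Given $\pE\in\pB(z,\nu)$, let $A$ be the Chern connection of the reduction $h$ of Proposition \ref{solve}. The map $\sigma'=e^{-S/2}\sigma$ is an isomorphism from $P_0$ to this reduction. Since $b$ and $\nabla S$ are $O_*(r^{-2})$, we have
\begin{equation}\label{optimal}
\sigma'^*A-A_0=O_*(r^{-2}).
\end{equation}
In particular $A$ has finite energy. The error is integrable along $\gamma$, so there is a unique framing for which $\sigma'$ is an asymptotic gauge. As $\sigma^{-1}\sigma'\to1$, the associated framed bundle is $\pE(E,\sigma)=\pE$. This proves surjectivity, and so Theorem \ref{main}.

Every instanton admits a framing for some $z$, and so is isomorphic to one of those just constructed. Theorem \ref{sharp} is then (\ref{optimal}).
\end{proof}

The exponent in Theorem \ref{sharp} cannot be improved. Indeed, take the $U(1)$ instanton whose Higgs field is a Dirac monopole at one point $p_i$, other than the barycentre of the $p_i$. Its curvature differs from that of $A_0$ by a dipole term of order $r^{-3}$.

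\subsection{Continuity}

A sequence converges in $\pM(z,\nu)$ if it can be realised on one bundle, with one asymptotic gauge and uniform constants, so as to converge smoothly on compact sets. A sequence converges in $\pB(z,\nu)$ if it is given by locally uniformly convergent transition functions on one finite cover of $X$, one chart of which carries the framing.

\begin{proposition}\label{cont}
The bijection (\ref{map}) and its inverse preserve convergence.
\end{proposition}

\begin{proof}
If the instantons converge, then the forms $b$ converge in the weighted norms for any smaller $\epsilon$. So the fixed points in Proposition \ref{frames} converge, on fixed domains. Over the remaining compact part of $M$, convergent integrable operators have convergent local holomorphic frames \cite[Section 2.2]{DK}. Hence the transition functions converge.

Conversely, let the framed bundles converge. Cartan's matrix lemma gives convergent trivialisations of $\Gr_\pm$ over a large disc, and so convergent loops $\lambda_\pm$. A loop defining the trivial bundle on $\bP^1$ has a unique Birkhoff factorisation normalised at infinity, and this depends continuously on the loop \cite[Chapter 8]{PS}. Applying this to $\lambda_+$, we may assume that $\lambda_+=1$. The framing is then $fu_+$, in terms of the normal triple, and the normalised factor of the loop $q^\nu\lambda_-$ is $(q^\nu u_+^{-1}q^{-\nu})u_-$. This product therefore converges, and so do its two factors in $N^+$ and $Q^-$. Thus the normal triples converge.

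Using the same discs and cutoffs in Lemma \ref{approx}, we obtain convergent maps $\sigma$ with uniform bounds. The estimates of Proposition \ref{solve} are then uniform. Every subsequential limit of the metrics $h$ is a solution asymptotic to $h_0$ on the limit bundle, and there is only one such solution, by the injectivity argument above.
\end{proof}

\section{Bows and calorons}\label{sec:bows}

\subsection{Passing to generic holonomy}

\begin{proposition}\label{generic}
For every $z$ and every charge $\nu$ there are $z'$ and $\nu'$, arbitrarily close to $z$ and $\nu$, such that the centraliser of $z'$ is a maximal torus $T$, and there is a $T$-equivariant bijection $\pM(z,\nu)\cong\pM(z',\nu')$.
\end{proposition}

\begin{proof}
Choose a maximal torus $T$ containing $z$ and $e^{\ii\bR\nu}$. Let $\beta$ be a small positive multiple of a small generic perturbation of $\nu$ in $\ii\,\mathrm{Lie}\,T$. Then $Q^\pm(\beta)\subset Q^\pm(\nu)$ and $H(\beta)=T^c$. Put
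\[
z'=ze^{-2\pi\ii\beta},\qquad\nu'=\nu-k\beta.
\]
The centraliser of $z'$ is $T$, and $\nu'$ is a charge for it. By Theorem \ref{main}, it suffices to compare the holomorphic data.

Set $y=\xi$ near $C_\infty\cup F_\infty$, and $y=1/\psi$ near the rest of $C_0$. If $e$ is twisted by $z$, then $ey^{-\beta}$ is twisted by $z'$, and a transition function $g$ becomes $y^\beta gy^{-\beta}$. As $\beta$ is small, the Fourier expansion shows that the latter is bounded exactly when $g$ is bounded with residue in $Q^+(\beta)$ along $C_\infty$, or in $Q^-(\beta)$ along $C_0$. The new residue is the Levi component of the old. So a parabolic bundle of type $z'$ is one of type $z$ with reductions of its Levi bundles to $Q^\pm(\beta)$.

On the overlap the two choices of $y$ differ by $q^k$. Therefore a triple for $z'$ is adapted to $\nu'$ exactly when it comes from a triple for $z$ which lies in these reductions and is adapted to $\nu$ and $\beta$. By Lemma \ref{normal}, such a triple exists exactly for the bundles in $\pB(z,\nu)$, and its frame $f$ and the two reductions are unique. Forgetting the reductions is thus a bijection $\pB(z',\nu')\to\pB(z,\nu)$.
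\end{proof}

For $U(n)$, $SO(n)$ and $Sp(n/2)$, the element $z'$ has distinct eigenvalues in the standard representation. The bow descriptions of \cite{CH,CLS}, which require this, therefore describe the moduli spaces $\pM(z,\nu)$ for all $z$. The identification goes through the holomorphic bundles; we do not construct a Nahm transform at degenerate holonomy.

\subsection{Calorons, and trivial holonomy}

Let $k=0$, let $G$ be simply connected, and let the centraliser of $z$ be a torus. Then $\pB_z$ consists of the $G^c$-bundles on $\bP^1\times\bP^1$ trivialised along $F_\infty\cup C_\infty$, with a Borel reduction along $C_0$ that is standard over $\eta=\infty$. These are the based holomorphic maps from $\bP^1$ to the flag variety of the loop group \cite{At,HM}. Theorem \ref{main} thus classifies the calorons for any such group by rational maps, in line with Garland and Murray's view of them as Kac--Moody monopoles \cite{GM}.

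At the opposite extreme, take $z=1$ and any $k$. Then $\pB_1$ is the set of all $G^c$-bundles on $X$ trivialised along $F_\infty\cup C_\infty$, and the magnetic charge vanishes exactly when the bundle is trivial on $C_0$ too. A framed bundle which is trivial on the whole boundary is unaffected by blowing the boundary up or down. For $k=1$ we have $M\cong\bC^2$, so $\pB(1,0)$ is the set of framed bundles on $\bP^2$. By Donaldson's theorem \cite{Do84}, the framed $SU(n)$ instantons on Taub-NUT space with trivial holonomy and no magnetic charge are therefore in bijection with the framed instantons on $\bR^4$.

\end{document}
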